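\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\bL}{\bar\Lambda}
\newcommand{\sm}{\mathsf m}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Law}{Law}

\begin{document}

\title{On the rate of convergence of spin distributions for even $p$-spin models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a polynomial rate of convergence for the spin distributions of mixed even $p$-spin models, including the Sherrington--Kirkpatrick model, at every temperature and external field and without any perturbation. The law of $k$ spins in $n$ replicas is within $Ckn^4N^{-c}$, in total variation, of the law built from the branching diffusions of Auffinger and Jagannath. Their description therefore remains valid for polynomially many sites and replicas. We also obtain polynomial rates for the overlap array, the Ghirlanda--Guerra identities and ultrametricity.
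\end{abstract}

\maketitle

\section{Introduction}

Consider the mixed even $p$-spin Hamiltonian on $\{-1,1\}^N$,
\[
H_N(\sigma)=\sum_{p\ge2\text{ even}}\frac{\beta_p}{N^{(p-1)/2}}\sum_{i_1,\dots,i_p\le N}g_{i_1\dots i_p}\sigma_{i_1}\cdots\sigma_{i_p},
\]
with independent standard Gaussian couplings. Its covariance is $N\xi(R(\sigma,\tau))$, where $\xi(x)=\sum_p\beta_p^2x^p$ and $R(\sigma,\tau)=N^{-1}\sum_i\sigma_i\tau_i$. We assume that $0<\xi(2)<\infty$, and we let $p_0$ be the smallest $p$ with $\beta_p\ne0$. The Sherrington--Kirkpatrick (SK) model is the case $\xi(x)=\beta_2^2x^2$. Fix $h\in\mathbb R$ and let $G_N$ be the Gibbs measure of $\cH(\sigma)=H_N(\sigma)+h\sum_i\sigma_i$. We write $\sigma^1,\sigma^2,\dots$ for independent replicas drawn from $G_N$, $R_{\ell\ell'}=R(\sigma^\ell,\sigma^{\ell'})$ for their overlaps, and $\langle\cdot\rangle$ for the Gibbs average. The symbols $\Pb$ and $\E$ refer to the disorder and the replicas together. The law of the array $(\sigma_i^\ell)$ is the spin distribution.

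Panchenko \cite{PanSD} showed that, after a small perturbation, the limiting spin distribution is determined by the overlaps. He computed it from Ruelle probability cascades, using the invariance of Bolthausen and Sznitman \cite{BS}. Auffinger and Jagannath \cite{AJ} expressed the limit, for generic models, through a family of branching diffusions. Recently, Aronow and Lopatto \cite{AL} proved that the overlap array of every even model converges to that of the cascade, with no perturbation and no genericity.

These are limit theorems for a fixed number of sites and replicas, and they do not bound the error. The goal of this paper is to prove that, for even models, the formula of \cite{AJ} holds at finite $N$ with a polynomially small error. We know of no earlier rate for spin or overlap distributions that holds at all temperatures.

\subsection{Main results}
Background material is collected in the Appendix. We identify a probability measure on $[0,1]$ with its distribution function. Let $\zeta$ be the Parisi measure, and let $u$ solve
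\begin{equation}\label{eq:pde}
u_t+\tfrac12\xi''(t)\big(u_{xx}+\zeta(t)u_x^2\big)=0,\qquad u(1,x)=\log2\cosh x.
\end{equation}

A symmetric matrix $Q$ with entries in $[0,1]$ and unit diagonal is \emph{ultrametric} if $Q_{\ell\ell'}\ge\min(Q_{\ell j},Q_{j\ell'})$ for all indices. Given such an $n\times n$ matrix and independent Brownian motions $W^1,\dots,W^n$, the \emph{driving process} is
\begin{equation}\label{eq:driving}
dB_t^\ell=dW_t^{j},\qquad j=\min\{j':Q_{\ell j'}>t\}.
\end{equation}
Thus $B^\ell$ and $B^{\ell'}$ separate at time $Q_{\ell\ell'}$. The \emph{local field process} is
\begin{equation}\label{eq:sde}
dX_t^\ell=\xi''(t)\zeta(t)u_x(t,X^\ell_t)\,dt+\sqrt{\xi''(t)}\,dB^\ell_t,\qquad X_0^\ell=h.
\end{equation}
Given these processes, let $S^1,\dots,S^n\in\{-1,1\}$ be independent with means $\tanh X_1^\ell$. Denote their joint law by $\mu_Q$.

Now let $Q$ be the overlap array of the Ruelle probability cascade with parameter $\zeta$. Given $Q$, let the vectors $(S_i^\ell)_\ell$, $i\ge1$, be independent with law $\mu_Q$. This is the array of \cite{AJ}. If $h\neq0$, set $\chi_\ell=1$. If $h=0$, let the $\chi_\ell$ be independent uniform signs, which account for the symmetry $\sigma\mapsto-\sigma$.

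\begin{thm}\label{thm:spins}
There are $c_0=c_0(p_0)>0$ and $C=C(\xi,h)$ such that, for all $N$, $k\le N$ and $n\ge1$,
\[
d_{\rm TV}\Big(\Law\big((\sigma_i^\ell)_{i\le k,\ell\le n}\big),\ \Law\big((\chi_\ell S_i^\ell)_{i\le k,\ell\le n}\big)\Big)\le C\,k\,n^4N^{-c_0}.
\]
\end{thm}

In particular, the formula is accurate for $N^{c_0/6}$ sites and $N^{c_0/6}$ replicas at once. The main step is a quantitative form of the Parisi ansatz.

\begin{thm}\label{thm:overlaps}
For all $N$ and $n$, the replicas can be coupled with $(Q,\chi)$ so that
\[
\Pb\Big(\max_{\ell,\ell'\le n}|R_{\ell\ell'}-\chi_\ell\chi_{\ell'}Q_{\ell\ell'}|>CN^{-c_0}\Big)\le Cn^4N^{-c_0}.
\]
\end{thm}

\begin{rem}
We do not treat odd interactions, because our two interpolations use that $\xi$ is even and convex. Theorem \ref{thm:spins} therefore does not contain the qualitative theorem of \cite{AJ}, whose generic models have odd terms. The exponent $c_0$ is explicit but far from optimal. Some restriction on $k$ is to be expected: in the critical SK model the overlap is of order $N^{-1/3}$ \cite{DH}, which should be visible on $N^{2/3}$ sites.
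\end{rem}

As an application, we obtain a rate for Gibbs averages at fixed disorder. Let $f$ be a $[0,1]$-valued function of the first $k$ spins of $n$ replicas. Evaluate $f$ on $r$ disjoint groups of $n$ replicas of the array $(\chi_\ell S_i^\ell)$, and let $\langle f\rangle_\infty$ be the almost sure limit of the average as $r\to\infty$. We write $W_1$ for the Wasserstein distance.

\begin{cor}\label{cor:quenched}
We have $W_1\big(\Law\langle f\rangle,\Law\langle f\rangle_\infty\big)\le C(kn^4N^{-c_0})^{1/9}$.
\end{cor}

The proofs rest on the fact that the law of the disorder given the replicas is log-concave. This fact has recently been used to study free energies; see \cite{BM,CHI}. In Section \ref{sec:ref} we fix one replica and apply Guerra's interpolation \cite{Gue} to negative powers of the Franz--Parisi partition functions \cite{FP} around it. This shows that the overlap law at finite $N$ nearly minimizes the Parisi functional, even after a tilt of size $e^{o(N)}$. In Section \ref{sec:gg} we deduce a version of Panchenko's invariance principle \cite{PanUM} that applies to very rare events. We then run his duplication argument with polynomially many copies. In Section \ref{sec:main} we pass from overlaps to spins by an interpolation for several replicas, of the type found in \cite[Chapter 15]{TalBook} and used for products of spins in \cite{AL}.

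\section{The overlap with a reference replica}\label{sec:ref}

Throughout, $N$ is large, and $C,c>0$ depend only on $\xi$ and $h$. We set
\[
\vartheta(t)=t\xi'(t)-\xi(t),\qquad \gamma=\frac1{162\,p_0},\qquad \bar\sigma=\frac1N\sum_i\sigma_i,\qquad \sm=u_x(0,h).
\]
Note that $|\sm|<1$, and that $\sm=0$ only if $h=0$. For $2/N\le\omega\le c$ let
\[
\Sigma_\omega=\{\sigma:|\bar\sigma-\sm|\le\omega\}.
\]
We take $c$ so small that, on $\Sigma_\omega$, $|\bar\sigma|$ is bounded away from $1$, and also from $0$ if $h\ne0$. In this section and the next, \emph{replicas are drawn from $G=G_N(\cdot\,|\,\Sigma_\omega)$}, and $Z$ is the partition function on $\Sigma_\omega$. Corollary \ref{cor:free} will remove this restriction.

Write $H_N(\sigma)=(g,\phi(\sigma))$, where $g$ is a standard Gaussian vector in a finite-dimensional Euclidean space and $|\phi(\sigma)|^2=N\xi(1)$. Given $\sigma^1,\dots,\sigma^n$, the density of $g$ relative to the standard Gaussian measure is proportional to $\exp(\sum_\ell\cH(\sigma^\ell)-n\log Z)$. Since $\log Z$ is convex in $g$, this law is strongly log-concave in the sense of Appendix \ref{app:lc}.

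In this section we allow $\xi$ to be replaced by $b\xi$, for $b\in(0,1]$, with $h$ and $\sm$ unchanged. We keep writing $\xi$ for $b\xi$, and no constant depends on $b$. With $\cP$ as in \eqref{eq:P}, let $(\zeta_b,h_b)$ minimize the convex functional
\[
\cP^*(\pi,x)=\cP(\pi,x)-\sm x.
\]
Then $|h_b|\le C$, and we may take $(\zeta_1,h_1)=(\zeta,h)$.

\subsection{An interpolation}
Fix $\sigma\in\Sigma_\omega$, and let $Z_q$ be the sum of $e^{\cH(\tau)}$ over $\tau\in\Sigma_\omega$ with $R(\sigma,\tau)=q$. Let $\Lambda=(\Lambda_q)$ be a probability measure on the values of $q$ that occur, of which there are at most $N+1$. Let $\bL$ be the law of $|q|$ under $\Lambda$. Define
\[
I(\Lambda)=\log\Big(N_\sigma\,\E\exp\Big(\cH(\sigma)-\sum_q\Lambda_q\log Z_q\Big)\Big),\qquad N_\sigma=\#\{\tau:\bar\tau=\bar\sigma\}.
\]

Until the end of Section \ref{sub:stab}, $u$ denotes the solution $u^{\bL}$ of \eqref{eq:pde} with $\bL$ in place of $\zeta$. Choose $x$ with $u_x(0,x)=\bar\sigma$, so that $|\bar\sigma|\le|x|\le C|\bar\sigma|$. Let $X$ be the local field process for $\bL$ started from $x$, and let $S$ be a spin with conditional mean $\tanh X_1$. Put
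\[
m_t=u_x(t,X_t),\qquad \Gamma(t)=\E m_t^2,\qquad \tilde X_t=X_t-2x,\qquad \tilde m_t=u_x(t,\tilde X_t).
\]
For $r\in[0,1]$ and $V\in\{X_r,\tilde X_r\}$, define
\[
e(r,V)=\sup_{\pi,\lambda}\Big\{\E\big[u(r,V)-u^\pi(r,V+\lambda S)\big]+\lambda r-\frac12\int_r^1\vartheta'(\bL-\pi)\,dt\Big\}\ge0.
\]
The supremum is over $\lambda\in\mathbb R$ and nondecreasing $\pi:[r,1]\to[0,1]$. By It\^o's formula and the evenness of $u$,
\[
e_0(r):=\E\big[u(r,X_r)-u(r,\tilde X_r)\big]=\frac12\int_0^r\xi''\bL\,\E(m_t-\tilde m_t)^2\,dt\ge0.
\]

\begin{lem}\label{lem:interp}
We have
\[
\sum_{q\ge0}\Lambda_qe(q,X_q)+\sum_{q<0}\Lambda_q\big(e(|q|,\tilde X_{|q|})+e_0(|q|)\big)\le\frac{I(\Lambda)+\log(N+1)}N+C\omega.
\]
\end{lem}

\begin{proof}
Fix $\pi_q$ and $\lambda_q$ for each $q$. By continuity, we may assume that $\pi_q$ is a step function with values in $(0,1)$. Magnetizations in $\Sigma_\omega$ differ by at most $2\omega$, so replacing $h$ by $x$ changes $I(\Lambda)$ by at most $C\omega N$. We make this replacement, and we set $\sgn0=1$.

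Let $y_0,y_1,\dots,y_N$ be independent centered Gaussian processes with independent increments. The variance of $y_0(t)$ is $\vartheta(t)$, and that of $y_i(t)$ is $\xi'(t)$ for $i\ge1$. For each $q$, take an independent cascade $(v_\alpha)$ with parameter $\pi_q$ and overlaps $q_{\alpha\alpha'}\in[|q|,1]$, where $q_{\alpha\alpha}=1$. Equip it with independent Gaussian fields $z_{i,\alpha}$. Their covariance is $\vartheta(q_{\alpha\alpha'})-\vartheta(|q|)$ for $i=0$, and $\xi'(q_{\alpha\alpha'})-\xi'(|q|)$ for $i\geq1$. For $s\in[0,1]$ and $R(\sigma,\tau)=q$, set
\begin{align*}
\cH_s(\sigma)&=\sqrt sH_N(\sigma)+xN\bar\sigma+\sqrt{1-s}\sum_{i\ge1}y_i(1)\sigma_i+\sqrt{sN}\,y_0(1),\\
\cH_s(\tau,\alpha)&=\sqrt sH_N(\tau)+xN\bar\tau+\sqrt{1-s}\,\sgn(q)\sum_{i\ge1}\big(y_i(|q|)+z_{i,\alpha}\big)\tau_i+\sqrt{sN}\big(y_0(|q|)+z_{0,\alpha}\big).
\end{align*}
Let $F_q(s)=\E'\log\sum_{\alpha,\tau}v_\alpha e^{\cH_s(\tau,\alpha)}$, where $\tau$ runs over the terms of $Z_q$ and $\E'$ averages only over $v$ and $z$. Define
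\[
\varphi(s)=\log\Big(N_\sigma\,\E\exp\Big(\cH_s(\sigma)-\sum_q\Lambda_qF_q(s)\Big)\Big).
\]

Let $\Delta(y,r)=\xi(y)-y\xi'(r)+\vartheta(r)$. By convexity $\Delta\ge0$, and $\Delta(r,r)=0$. Gaussian integration by parts gives
\begin{align*}
\frac2N\varphi'(s)={}&\Delta(1,1)-\sum_q\Lambda_q\big(2\Delta(|q|,|q|)+\Delta(1,1)\big)+\sum_q\Lambda_q\hat\E\,\Delta\big(R(\tau,\tau'),q_{\alpha\alpha'}\big)\\
&+\sum_{q,q'}\Lambda_q\Lambda_{q'}\hat\E\,\Delta\big(\sgn(q)\sgn(q')R(\tau,\tau''),|q|\wedge|q'|\big).
\end{align*}
Here $(\tau,\alpha)$ and $(\tau',\alpha')$ are two samples from the Gibbs measure of $F_q(s)$. The sample $\tau''$ comes from that of $F_{q'}(s)$, with an independent cascade. The average $\hat\E$ uses the law of $(g,y)$ tilted by the integrand of $\varphi$. The terms with a negative sign vanish, so $\varphi(1)\ge\varphi(0)$.

At $s=1$, the variable $y_0(1)-\sum_q\Lambda_qy_0(|q|)=\int\bL\,dy_0$ has variance $\sum_q\Lambda_q\int_{|q|}^1\vartheta'\bL$. By \eqref{eq:rpc},
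\[
\varphi(1)=I(\Lambda)+\frac N2\sum_q\Lambda_q\int_{|q|}^1\vartheta'(\bL-\pi_q)\,dt.
\]

At $s=0$, bound the indicator of $R(\sigma,\tau)=q$ by $\exp\big(N\lambda_q(\sgn(q)R(\sigma,\tau)-|q|)\big)$ and sum over the whole cube. By \eqref{eq:rpc},
\[
F_q(0)\le\sum_{i\ge1}u^{\pi_q}\big(|q|,\,y_i(|q|)+\sgn(q)x+\lambda_q\sigma_i\big)-N\lambda_q|q|.
\]
After this substitution, the expectation in $\varphi(0)$ is a product over the sites. Let $V_q=X_q$ for $q\ge0$ and $V_q=\tilde X_{|q|}$ for $q<0$. By \eqref{eq:girs}, the factor of a site with $\sigma_i=\varsigma$ is
\[
\Pb(S=\varsigma)\,\E\big[e^{U}\,\big|\,S=\varsigma\big],\qquad U=\sum_q\Lambda_q\big(u(|q|,X_{|q|})-u^{\pi_q}(|q|,V_q+\lambda_qS)\big).
\]
Since $\E S=\bar\sigma$, the fraction of such sites is $\Pb(S=\varsigma)$. In particular, $N_\sigma\prod_i\Pb(S=\sigma_i)\ge1/(N+1)$. Jensen's inequality now gives
\[
\varphi(0)\ge N\E U+N\sum_q\Lambda_q\lambda_q|q|-\log(N+1).
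\]
It remains to optimize over $\pi_q$ and $\lambda_q$, separately for each $q$.
\end{proof}

\subsection{Stability of the Parisi measure}\label{sub:stab}
For $t\ge r$, let $\Gamma_V(t)$ be the second moment of $u_x(t,\cdot)$ along the local field process started from $V$ at time $r$. It is nondecreasing in $t$, and it equals $\Gamma(t)$ when $V=X_r$.

\begin{lem}\label{lem:foc}
For every nondecreasing $\rho:[r,1]\to[0,1]$,
\[
\big|\E[Su_x(r,V)]-r\big|\le\sqrt{2e(r,V)},\qquad\int_r^1\xi''(\bL-\rho)(\Gamma_V(t)-t)\,dt\le C\sqrt{e(r,V)}.
\]
\end{lem}

\begin{proof}
For the first bound, take $\pi=\bL$, use $u_{xx}\le1$, and optimize over $\lambda$. For the second, call the integral $J$ and suppose $J>0$. Take $\lambda=0$ and $\pi=\bL+\varepsilon(\rho-\bL)$. By \eqref{eq:bounds} and \eqref{eq:diff}, $e(r,V)\ge\varepsilon J/2-C\varepsilon^2$. Now choose $\varepsilon=cJ$.
\end{proof}

\begin{prop}\label{prop:stab}
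Suppose that $I(\Lambda)\le\delta N$, where $\delta\ge\max(\omega,N^{-1/4})$. Then $W_1(\bL,\zeta_b)\le C\delta^\gamma/b$. If $h\ne0$, then also $\Lambda([-1,0))\le C\delta^{1/3}/b^2$.
\end{prop}

\begin{proof}
The right side in Lemma \ref{lem:interp} is at most $C\delta$. We may assume that $\delta_1=\delta^{1/3}/b^2$ is small.

\emph{Step 1: negative overlaps.} We claim that
\begin{equation}\label{eq:step1}
\int\min\big(1,e(r,X_r)\big)\,d\bL(r)\le C\delta_1.
\end{equation}
If $h=0$, then $|x|\le C\omega$ and $e(r,X_r)\le e(r,\tilde X_r)+4|x|$, so the claim follows from Lemma \ref{lem:interp}.

If $h\ne0$, it suffices to prove the last assertion of the proposition. Now $|x|\ge c$, so $\E(m_t-\tilde m_t)^2\ge c$ for all $t$, by \eqref{eq:bounds}. Fix $r$, and suppose that $e=e(r,\tilde X_r)+e_0(r)$ is smaller than a small constant. Then $\int_0^r\xi''\bL\le Ce$. Hence $X_r$ and $\tilde X_r$ are within $Ce$ of $x+y$ and $-x+y$, where $y$ is a centered Gaussian variable. By symmetry, $|\E\tilde m_r^2-\E m_r^2|\le Ce$. Lemma \ref{lem:foc} gives $|\E m_r\tilde m_r-r|\le\sqrt{2e}$. Therefore
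\[
\Gamma_{\tilde X_r}(r)=\E\tilde m_r^2\ge\E m_r\tilde m_r+\tfrac12\E(m_r-\tilde m_r)^2-Ce\ge r+2c_1
\]
for a constant $c_1>0$. Apply Lemma \ref{lem:foc} with $\rho=0$ on $[r,r+c_1)$ and $\rho=\bL$ afterwards. This gives $\bL(r)c_1\xi'(c_1)\le C\sqrt e$. Thus $e\ge cb^2\bL(r)^2$, and this also holds when $e$ is not small. The points with $\bL(r)<\delta^{1/3}$ have total mass at most $\delta^{1/3}$. By Lemma \ref{lem:interp}, the other negative overlaps have mass at most $C\delta^{1/3}/b^2$.

\emph{Step 2: near optimality.} Let $\varepsilon=\delta_1^{1/9}$. By \eqref{eq:step1}, one of the quantiles $r$ of $\bL$ of order between $\varepsilon$ and $2\varepsilon$ satisfies $e(r,X_r)\le C\varepsilon^8$. Thus $\bL(r)\ge\varepsilon$, and $\bL\le2\varepsilon$ on $[0,r)$. By Lemma \ref{lem:foc},
\begin{equation}\label{eq:step2}
|\Gamma(r)-r|\le C\varepsilon^4,\qquad\int_r^1\xi''(\bL-\rho)(\Gamma-t)\,dt\le C\varepsilon^4\quad\text{for all }\rho.
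\end{equation}
Since $\Gamma(1)\le1-c$, the point $r$ is bounded away from $1$.

Suppose that $\Gamma'(r)=1+y$ with $y>0$. By \eqref{eq:gamma}, $\Gamma'$ is Lipschitz and $\xi''(r)\ge\Gamma'(r)>1$. So $\Gamma(t)-t\ge y(t-r)/2-C\varepsilon^4$ on $[r,r+cy]$. Taking $\rho=0$ on this interval and $\rho=\bL$ afterwards gives $\varepsilon y^3\le C\varepsilon^4$. We conclude that $\Gamma'(r)\le1+C\varepsilon$.

On $[0,r)$ we have $\bL\le2\varepsilon$, and $\xi''$ is nondecreasing. Hence \eqref{eq:gamma} gives $\Gamma'\le1+C\varepsilon$ on $[0,r]$, and so $\Gamma(t)\ge t-C\varepsilon$ there. It follows that $(\bL-\zeta_b)(\Gamma-t)\le C\varepsilon$ on $[0,r)$. We combine this with \eqref{eq:step2} for $\rho=\zeta_b$. By the convexity of $\cP^*$,
\begin{equation}\label{eq:nearmin}
\cP^*(\bL,x)-\cP^*(\zeta_b,h_b)\le\frac12\int_0^1\xi''(\bL-\zeta_b)(\Gamma-t)\,dt+(\bar\sigma-\sm)(x-h_b)\le C\varepsilon.
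\end{equation}

\emph{Step 3: strict convexity.} We quantify the uniqueness argument of \cite{AC,JT}. Let $X^\circ$ and $m^\circ$ be the processes for the midpoint of $(\bL,x)$ and $(\zeta_b,h_b)$. Put
\[
A(t)=\int_t^1\xi''(\bL-\zeta_b)\,ds,\qquad D=\frac{x-h_b}2+\frac12\int_0^1\xi''(\bL-\zeta_b)m_t^\circ\,dt.
\]
Use the control $m^\circ$ in \eqref{eq:control} at both endpoints. The value of $\cP^*$ at the midpoint is at least its minimum, and $D$ is bounded. So \eqref{eq:nearmin} gives
\[
C\varepsilon\ge\E\log\frac{\cosh(X_1^\circ+D)\cosh(X_1^\circ-D)}{\cosh^2X_1^\circ}\ge c\,\E\frac{D^2}{\cosh^2X_1^\circ}\ge c(\E D^2)^2.
\]
The last step is the Cauchy--Schwarz inequality.

Now $D-\E D=\frac12\int A\,dm^\circ$, so $\E D^2\ge c\int A^2\xi''$ by \eqref{eq:bounds} and \eqref{eq:gamma}. As a function of $\xi'(t)$, $A$ is $1$-Lipschitz, and $A(1)=0$. Hence $\|A\|_\infty^3\le3\int A^2\xi''$, which gives $\|A\|_\infty\le C\delta_1^{1/54}$.

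Finally, split $[0,1]$ into intervals $J$ of equal length $w$. On each of them,
\[
|\bL-\zeta_b|\le\operatorname{osc}_J\bL+\operatorname{osc}_J\zeta_b+\frac{2\|A\|_\infty}{\int_J\xi''},\qquad\int_J\xi''\ge cb\,w^{p_0-1}.
\]
Integrating and optimizing over $w$ gives $W_1(\bL,\zeta_b)\le C(\|A\|_\infty/b)^{1/p_0}\le C\delta^\gamma/b$.
\end{proof}

\subsection{Tilted Gibbs measures and the free energy}
For a vector $a=(a_q)$, let $Z^a=\sum_qe^{a_q}Z_q$. Let $G^a$ be the Gibbs measure of $\cH(\tau)+a_{R(\sigma,\tau)}$ on $\Sigma_\omega$. Define
\[
\Psi_\sigma(a)=\log\E\big[Z/Z^a\,\big|\,\sigma^1=\sigma\big],\qquad\Lambda^a=-\nabla\Psi_\sigma(a).
\]
Let $\nu^a$ be the law of $g$ whose density is proportional to $e^{\cH(\sigma)}/Z^a$. Then $\Lambda^a$ is the law of $R(\sigma,\tau)$ when $g\sim\nu^a$ and $\tau\sim G^a$. In particular, $\Lambda^0$ is the law of $R_{12}$ given $\sigma^1=\sigma$.

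\begin{prop}\label{prop:tilt}
Let $\max(\omega,N^{-1/4})\le\kappa\le1$ and $\max_q|a_q|\le\kappa N$. For every $\sigma\in\Sigma_\omega$, the measure $\Lambda^a$ satisfies the conclusions of Proposition \ref{prop:stab} with $\delta=C\kappa$.
\end{prop}

\begin{proof}
Write $\Lambda=\Lambda^a$. Let $\nu_\Lambda$ be the law of $g$ with density proportional to the integrand of $I(\Lambda)$, and set $a'_q=-\int\log Z_q\,d\nu_\Lambda$. The law $\nu_\Lambda$ is strongly log-concave, and $\log Z_q$ is $C\sqrt N$-Lipschitz. Hence $\max_q|a'_q+\log Z_q|\le C\sqrt{N\log N}$ with $\nu_\Lambda$-probability at least $1/2$. On this event,
\[
\log Z^{a'}\le\sum_q\Lambda_q(a'_q+\log Z_q)+C\sqrt{N\log N}.
\]
By the symmetry between sites, $N_\sigma\Pb(\sigma^1=\sigma)\le1$. It follows that
\[
I(\Lambda)\le\Psi_\sigma(a')+(\Lambda,a')+C\sqrt{N\log N}.
\]
The function $\log Z^a$ is jointly convex in $(g,a)$, so $\Psi_\sigma$ is concave by Pr\'ekopa's theorem. Therefore
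\[
\Psi_\sigma(a')+(\Lambda,a')\le\Psi_\sigma(a)+(\Lambda,a)\le2\kappa N.\qedhere
\]
\end{proof}

We now return to the original $\xi$. Let $F_N$ be the expected free energy per site on the whole cube.

\begin{cor}\label{cor:free}
We have $F_N\ge\cP(\zeta,h)-CN^{-\gamma/8}$. For $\omega=N^{-\gamma/20}$, we have $\E G_N(\Sigma_\omega^c)\le Ce^{-c\sqrt N}$.
\end{cor}

\begin{proof}
By \eqref{eq:guerra}, the expected free energy with field $h\pm\omega$ is at most $\cP(\zeta,h)\pm\omega\sm+\omega^2/2$. Chernoff's bound and Gaussian concentration then give
\begin{equation}\label{eq:window}
\E G_N(\Sigma_\omega^c)\le Ce^{-cN\omega^4}\qquad\text{whenever }F_N\ge\cP(\zeta,h)-\omega^2/8.
\end{equation}
So the second claim follows from the first.

Let $F_N^\omega(b)$ be the expected free energy on $\Sigma_\omega$ for the mixture $b\xi$, and let $\kappa=\max(\omega,N^{-1/4})$. Its derivative in $b$ is $\frac12(\xi(1)-\E\xi(R_{12}))$. By Proposition \ref{prop:tilt}, this is within $C\min(1,\kappa^\gamma/b)$ of a number that depends on neither $N$ nor $\omega$. By Stirling's formula, $F_N^\omega(0)$ is within $C\kappa$ of a constant. Integrating over $b$, we get $|F_N^\omega(1)-F_*|\le C\kappa^{\gamma/2}$ for a constant $F_*$.

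For fixed $\omega$, the Parisi formula and \eqref{eq:window} show that $F_N^\omega(1)\to\cP(\zeta,h)$. Letting $\omega\to0$ gives $F_*=\cP(\zeta,h)$. Finally, $F_N\ge F_N^{2/N}(1)$.
\end{proof}

\section{Ghirlanda--Guerra identities and ultrametricity}\label{sec:gg}

From now on, $b=1$ and $\omega=N^{-\gamma/20}$.

\subsection{An invariance principle}
The next result is a one-sided form of Panchenko's invariance \cite{PanUM}. Its error is small on the scale of the tilt, and it applies to very rare events.

\begin{prop}\label{prop:inv}
Let $\omega\le\kappa\le1$, and let $\psi:[0,1]\to[-1,1]$ be $K$-Lipschitz, where $K\ge1$. There is a function $d\ge0$ on $\Sigma_\omega^2$, with $\E d(\sigma^1,\sigma^2)\le CK\kappa^\gamma$, that has the following property. If $n\ge1$ and $E$ is an event determined by $\sigma^1,\dots,\sigma^n$ with $\Pb(E)\ge\exp(-N\kappa^6/n^2)$, then
\[
\frac1{\kappa N}\log\E\Bigg[\frac{\exp\big(\kappa N\sum_{\ell=2}^n\psi(|R_{1\ell}|)\big)}{\big\langle\exp\big(\kappa N\psi(|R(\sigma^1,\cdot)|)\big)\big\rangle^n}\,\Bigg|\,E\Bigg]\ge-\int\psi\,d\zeta-\sum_{\ell=2}^n\E[d(\sigma^1,\sigma^\ell)\,|\,E]-CK\kappa^\gamma.
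\]
\end{prop}

\begin{proof}
Let $a_q=\kappa N\psi(|q|)$, and condition on $\sigma^1=\sigma$. Since $\Psi_\sigma(a)=-\int_0^1(\Lambda^{sa},a)\,ds$, Proposition \ref{prop:tilt} gives
\begin{equation}\label{eq:linear}
\Big|\Psi_\sigma(a)+\kappa N\int\psi\,d\zeta\Big|+\big|\Psi_\sigma(a)+(\Lambda^0,a)\big|\le CK\kappa^{1+\gamma}N.
\end{equation}

We couple $g\sim\nu^0$ with $\nu^a$ by a Lipschitz map. Let $\varepsilon=\kappa^2/2$, let $z$ be an independent standard Gaussian vector, and put $g_\varepsilon=\sqrt{1-\varepsilon}\,g+\sqrt\varepsilon\,z$. The law $\nu_\varepsilon$ of $g_\varepsilon$ has a Lebesgue density $e^{-V}$ with $\nabla^2V\le1/\varepsilon$. By Caffarelli's theorem, the Brenier map $T=T_\sigma$ from $\nu_\varepsilon$ to $\nu^a$ is $\varepsilon^{-1/2}$-Lipschitz. We indicate the disorder by a subscript, and set
\[
g'=T(g_\varepsilon),\qquad Y(\tau)=\log G_g(\tau)-\log G^a_{g'}(\tau).
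\]

We first bound the mean of $Y(\sigma^2)$. Let $\Ent$ denote entropy relative to the standard Gaussian measure. The log-density of $\nu^0$ has gradient $U(g)=\phi(\sigma)-\langle\phi\rangle_g$, and $|U|\le C\sqrt N$. Moreover,
\[
\Ent(\nu^a)-\Ent(\nu^0)=\E(g'-g,\phi(\sigma))-\E\log Z^a(g')+\E\log Z(g)-\Psi_\sigma(a).
\]
Consequently,
\begin{equation}\label{eq:meanY}
\E Y(\sigma^2)=-\Psi_\sigma(a)-(\Lambda^0,a)+\E(g'-g,U(g))-\Ent(\nu^a)+\Ent(\nu^0).
\end{equation}
By \eqref{eq:ou} and \eqref{eq:tangent},
\[
\Ent(\nu^a)-\Ent(\nu^0)\ge\sqrt{1-\varepsilon}\,\E(g'-g_\varepsilon,U(g))-C\varepsilon N.
\]
By Jensen's inequality, $\Pb(\sigma^1=\sigma)\ge e^{-CN}$. So the densities of $\nu^0$ and $\nu^a$ are at most $e^{CN}$, and $\E\max_\tau|H_N(\tau)|\le CN$ under both laws. Thus $\E(g,U(g))$ and $\E(g',U(g))$ are $O(N)$. Since $\E(z,U(g))=0$, the last three terms of \eqref{eq:meanY} sum to at most $C\varepsilon N$. With \eqref{eq:linear}, we get $\E Y(\sigma^2)\le CK\kappa^{1+\gamma}N$.

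We have $\E e^{-Y(\sigma^2)}=1$, so the negative part of $Y(\sigma^2)$ has mean at most $1$. Hence the function
\[
d(\sigma,\tau)=\frac1{\kappa N}\big(\E[Y(\tau)\,|\,\sigma^1=\sigma,\sigma^2=\tau]\big)_+
\]
has the required mean.

Given $\sigma^1$ and $\sigma^\ell$, the law of $(g,z)$ is strongly log-concave, and $Y(\sigma^\ell)$ is a $C\sqrt N/\kappa$-Lipschitz function of $(g,z)$. So $Y(\sigma^\ell)-\E[Y(\sigma^\ell)|\sigma^1,\sigma^\ell]$ is sub-Gaussian with variance proxy $CN/\kappa^2$. Its mean given $E$ is then at most $C\kappa^{-1}\sqrt{N\log(1/\Pb(E))}\le C\kappa^2N/n$. By Jensen's inequality,
\[
\log\E\Big[e^{-\sum_{\ell=2}^nY(\sigma^\ell)}\,\Big|\,E\Big]\ge-\kappa N\sum_{\ell=2}^n\E[d(\sigma^1,\sigma^\ell)\,|\,E]-C\kappa^2N.
\]
The weight $e^{-\sum Y(\sigma^\ell)}$ changes the law of $\sigma^2,\dots,\sigma^n$ into $(G^a_{g'})^{\otimes(n-1)}$. Also, $g'$ has law $\nu^a$, whose density relative to $\nu^0$ is $e^{-\Psi_\sigma(a)}Z/Z^a$. Therefore
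\[
\E\Big[1_E\,e^{-\sum_{\ell=2}^nY(\sigma^\ell)}\Big]=\E\Big[1_E\,e^{-\Psi_{\sigma^1}(a)}\,e^{\sum_{\ell=2}^na_{R_{1\ell}}}\,(Z/Z^a)^n\Big].
\]
The claim follows from \eqref{eq:linear}.
\end{proof}

\begin{cor}\label{cor:gg}
For $\psi$ as above and $n\le N^{1/8}$,
\[
\E\Big|\,n\E\big[\psi(|R_{1,n+1}|)\,\big|\,\sigma^1,\dots,\sigma^n\big]-\int\psi\,d\zeta-\sum_{\ell=2}^n\psi(|R_{1\ell}|)\Big|\le CnK\omega^\gamma\log N.
\]
\end{cor}

\begin{proof}
Let $E$ be the event that the expression inside the absolute value exceeds $y>0$. By Pr\'ekopa's theorem, the function
\[
s\mapsto\log\E\big[\langle e^{s\psi(|R(\sigma^1,\cdot)|)}\rangle^{-n}\,\big|\,\sigma^1,\dots,\sigma^n\big]
\]
is concave. It vanishes at $0$, with derivative $-n\E[\psi(|R_{1,n+1}|)\,|\,\sigma^1,\dots,\sigma^n]$. So the left side in Proposition \ref{prop:inv} is at most $-\int\psi\,d\zeta-y$. Taking $\kappa=\omega$, we find that either $\Pb(E)\le e^{-N^{1/4}}$ or $y\le CnK\omega^\gamma/\Pb(E)$. The same holds for $-\psi$. Integrate over $y\in(0,2n]$.
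\end{proof}

\subsection{Ultrametricity}
Let $\eta=\omega^{\gamma/80}$ and $L=\lceil1/\eta\rceil$. For $r\in\eta\mathbb Z\cap[0,2]$, put $\psi_r(q)=\min(1,(q-r)_+/\eta)$. Let $d_*$ be the sum of the functions $d$ of Proposition \ref{prop:inv} over all these $\psi_r$ and over $\kappa\in\{\omega,\omega^{1/8}\}$. Then $\E d_*\le C\eta^8$. Call a pair $(\sigma,\tau)$ \emph{regular} if $d_*(\sigma,\tau)+d_*(\tau,\sigma)\le\eta^2/30$. Two replicas are regular with probability at least $1-C\eta^6$.

\begin{lem}\label{lem:copy}
Let $\kappa$ and $r$ be as above, with $\zeta([0,r])\ge\eta$, and let $2\le n\le L+2$. Let $E$ be a set of $n$-tuples with $\Pb(E)\ge\exp(-N\kappa^6/n^2)$. Suppose that on $E$, for every $\ell\ge2$, the pair $(\sigma^1,\sigma^\ell)$ is regular and $|R_{1\ell}|\le r$. Then, with probability at least $e^{-(L+2)\kappa N}$, independent replicas $\tau^1,\dots,\tau^L,\sigma^2,\dots,\sigma^n$ satisfy
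\[
(\tau^j,\sigma^2,\dots,\sigma^n)\in E\ \text{ for all }j,\qquad|R(\tau^i,\tau^j)|<r+\eta\ \text{ for all }i\ne j.
\]
\end{lem}

\begin{proof}
Put $t=\kappa N$, and define
\[
B(\sigma)=\{\tau:|R(\sigma,\tau)|\ge r+\eta\},\qquad f(\sigma)=\min\big(1,e^{-t}/G(B(\sigma))\big).
\]
Given $g$ and $\sigma^2,\dots,\sigma^n$, consider the measure $\lambda(d\tau)=f(\tau)1_E(\tau,\sigma^2,\dots,\sigma^n)G(d\tau)$. Let $M\le1$ be its total mass.

We apply Proposition \ref{prop:inv} to $\psi_r$. On $E$, the ratio there is at most $f(\sigma^1)$, and $\int\psi_r\,d\zeta\le1-\eta$. Each of the two error terms is at most $\eta/10$, and $\log(1/\Pb(E))\le\eta t/10$. Hence $\E M\ge2M_0$, where $M_0=\frac12e^{-t(1-\eta/2)}$. It follows that $\Pb(M\ge M_0)\ge M_0\ge e^{-t}$.

The relation $\tau\in B(\sigma)$ is symmetric, and $2f(\sigma)f(\tau)\le f(\sigma)^2+f(\tau)^2$. Therefore
\[
\lambda^{\otimes2}\big(\tau\in B(\sigma)\big)\le\int f(\sigma)G(B(\sigma))\,\lambda(d\sigma)\le e^{-t}M.
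\]
When $M\ge M_0$, the $L$-tuples with no such pair have $\lambda^{\otimes L}$-measure at least
\[
M^L\big(1-L^2e^{-t}/M\big)\ge\tfrac12e^{-Lt}.
\]
Since $\lambda\le G$, the lemma follows.
\end{proof}

\begin{prop}\label{prop:ultra}
With probability at least $1-C\eta$, if $|R_{23}|\ge\max(|R_{12}|,|R_{13}|)$, then
\[
|R_{13}-\sgn(R_{23})R_{12}|\le3\sqrt\eta.
\]
\end{prop}

\begin{proof}
For each possible value $q=(q_{12},q_{13},q_{23})$ of the overlaps, let $E_q$ be the event that they equal $q$ and that all three pairs are regular. Discard the values with $\Pb(E_q)<N^{-4}$, and those with $\zeta([0,|q_{23}|+\eta])<\eta$. There are at most $(N+1)^3$ values of $q$, and $W_1(\Law|R_{23}|,\zeta)\le\eta^2$ by Proposition \ref{prop:tilt}. So the remaining events $E_q$ have total probability at least $1-C\eta$.

Take a remaining $q$ in which $|q_{23}|$ is largest. Let $r$ be the smallest multiple of $\eta$ that is at least $|q_{23}|+\eta$. Apply Lemma \ref{lem:copy}, with $\kappa=\omega$, to replace $\sigma^3$ by copies $\tau^1,\dots,\tau^L$. The resulting event involves $L+2$ replicas, and its probability is at least
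\[
e^{-(L+2)\omega N}\ge\exp\big(-N\omega^{3/4}/(L+2)^2\big).
\]
On this event, $\sigma^2$ forms a regular pair with each of the other replicas, and these overlaps are at most $r$ in absolute value. So we may apply the lemma again, with $\kappa=\omega^{1/8}$, to replace $\sigma^2$ by $L$ copies.

The final event is nonempty. Take a point of it, and let $m$ and $m'$ be the averages of the copies of $\sigma^3$ and of $\sigma^2$. Then
\[
R(m,m),\ R(m',m')\le|q_{23}|+4\eta,\qquad R(m,m')=q_{23}.
\]
Hence $|m-\sgn(q_{23})m'|^2\le8\eta N$. Since $R(\sigma^1,m)=q_{13}$ and $R(\sigma^1,m')=q_{12}$, the claim follows from the Cauchy--Schwarz inequality.
\end{proof}

\section{Proofs of the main theorems}\label{sec:main}

Put $w=(3\sqrt\eta)^{1/2}$ and $c_0=\gamma^2/12800$, so that $\sqrt w\le CN^{-c_0}$. We may assume that $n\le N^{1/8}$, since the theorems are otherwise trivial. By Corollary \ref{cor:free}, the conclusions of Corollary \ref{cor:gg} and Proposition \ref{prop:ultra} can be used in the argument below at the cost of an event of probability $Cne^{-c\sqrt N}$: outside such an event, replicas drawn from $G$ and from $G_N$ can be coupled to agree.

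\subsection{Proof of Theorem \ref{thm:overlaps}}
Let $t_0=0$, and let $t_j=t_*+jw$ for $j\ge1$ as long as $t_j<1$. By averaging over $t_*\in[0,w)$, we can arrange that the set of points within $w^2$ of some $t_j$, $j\ge1$, has mass at most $Cw$ under both $\zeta$ and the law of $|R_{12}|$. Let $\lfloor q\rfloor$ be the largest $t_j\le q$. Let $\hat R$ and $\hat Q$ be the matrices with unit diagonal and off-diagonal entries $\lfloor|R_{\ell\ell'}|\rfloor$ and $\lfloor Q_{\ell\ell'}\rfloor$.

\begin{lem}\label{lem:round}
For $n$ replicas, $d_{\rm TV}(\Law\hat R,\Law\hat Q)\le Cn^4w$. With probability at least $1-Cn^3w$, the matrix $\hat R$ is ultrametric, and there are signs $\chi'_\ell$ such that
\[
\max_{\ell,\ell'}|\chi'_\ell\chi'_{\ell'}R_{\ell\ell'}-\hat R_{\ell\ell'}|\le2w.
\]
If $h\ne0$, these signs can be taken equal to $1$.
\end{lem}

\begin{proof}
By Corollary \ref{cor:free}, we may draw the replicas from $G$. Outside an event of probability $Cn^3w$, every triple satisfies Proposition \ref{prop:ultra}, and no $|R_{\ell\ell'}|$ is within $w^2$ of a point $t_j$ with $j\ge1$. The two smaller absolute overlaps in any triple then round to the same value, so $\hat R$ is ultrametric.

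Inside a class of the relation $\hat R_{\ell\ell'}\ge t_1$, Proposition \ref{prop:ultra} shows that the product of the three overlaps in any triple is positive. Choose a representative in each class, and let $\chi'_\ell$ be the sign of the overlap of $\sigma^\ell$ with it. Between classes, $|R_{\ell\ell'}|<2w$. If $h\ne0$, Proposition \ref{prop:tilt} gives $\Pb(R_{12}<0)\le C\omega^{1/3}\le Cw$, so no signs are needed. This proves the second claim.

For the first claim, we add the replicas one at a time. Suppose that the rounded matrices of $n$ and of $n+1$ replicas are both ultrametric. Call a class $\mathcal C\subset\{1,\dots,n\}$ of the relation $\hat R_{\ell\ell'}\ge t_j$ a \emph{cluster at level $j$}. The new replica \emph{joins} $\mathcal C$ if $\hat R_{\ell,n+1}\ge t_j$ for $\ell\in\mathcal C$. The new row is determined by the deepest cluster that it joins. The probability that this is $\mathcal C$ equals the probability of joining $\mathcal C$ minus the probabilities of joining its children. In the cascade, \eqref{eq:gg} shows that the conditional probability of joining $\mathcal C$ is
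\[
\big(|\mathcal C|-\zeta([0,t_j))\big)/n.
\]

Apply Corollary \ref{cor:gg} to $\psi(q)=\min(1,(q-t_j)_+/w^2)$, with each replica in turn in the role of $\sigma^1$. It shows that the same formula holds for our replicas. The expected error, summed over all clusters, is at most
\[
Cnw^{-3}\omega^\gamma\log N+Cnw\le Cnw.
\]
Each cluster enters at most two of the differences above. Adding the exceptional events, the conditional laws of the new row in the two models differ by at most $Cn^3w$ in expected total variation. Summing over the steps proves the first claim.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:overlaps}}]
By Lemma \ref{lem:round}, we can couple the replicas with $Q$ so that
\[
\max_{\ell,\ell'}|\chi'_\ell\chi'_{\ell'}R_{\ell\ell'}-Q_{\ell\ell'}|\le4w
\]
outside an event of probability $Cn^4w$. This is the claim if $h\ne0$. If $h=0$, replace $\sigma^\ell$ by $\chi_\ell\chi'_\ell\sigma^\ell$, with fresh uniform signs $\chi_\ell$. Since $G_N$ is symmetric, this does not change the law of the replicas.
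\end{proof}

\subsection{Proof of Theorem \ref{thm:spins}}
Let $f$ be a $[0,1]$-valued function of the spins of $n$ replicas at $k$ sites. Choose $M=\lfloor N/k\rfloor$ disjoint blocks of $k$ sites, and let $\bar f$ be the average of $f$ over these blocks. For an ultrametric matrix $Q$, let $A_Q$ be the set of $n$-tuples of configurations with $\max|R_{\ell\ell'}-Q_{\ell\ell'}|\le2w$.

\begin{lem}\label{lem:tree}
For $\lambda\ge0$,
\[
\E\log\sum_{A_Q}\exp\Big(\sum_{\ell\le n}\cH(\sigma^\ell)+\lambda M\bar f\Big)\le nN\cP(\zeta,h)+M\Big(\lambda\mu_Q^{\otimes k}(f)+\frac{\lambda^2}8\Big)+Cn^2w^2N.
\]
\end{lem}

\begin{proof}
We prove this for any step function in place of $\zeta$. The lemma then follows by continuity, at fixed $N$.

A \emph{segment} is a pair $(J,\mathcal C)$. Here $J$ belongs to a partition of $[0,1)$ into intervals on which both $\zeta(t)$ and the relation $Q_{\ell\ell'}>t$ are constant, and $\mathcal C$ is a class of that relation. Give the segment the parameter $\zeta(t)/|\mathcal C|$, for $t\in J$. For each replica, the parameters of its segments are nondecreasing in time. List all segments in nondecreasing order of the parameter, compatibly with time. Take a cascade $(v_\alpha)$ with one level for each segment. Ties, and the values $0$ and $1$, are handled by continuity.

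At the level of $(J,\mathcal C)$, add one Gaussian increment to the fields $z^\ell_{i,\alpha}$ of all $\ell\in\mathcal C$. Its variance is $\int_J\vartheta'$ for $i=0$ and $\int_J\xi''$ for $1\le i\le N$, and different $i$ are independent. The fields with indices $(\ell,\alpha)$ and $(\ell',\alpha')$ then have covariance $\vartheta(r)$ or $\xi'(r)$. Here $r$ is the total length of the segments that they share, and $r=Q_{\ell\ell'}$ when $\alpha=\alpha'$.

Let $\varphi(s)$ be the expected logarithm of
\[
\sum_\alpha v_\alpha\sum_{A_Q}\exp\Big(\lambda M\bar f+\sum_\ell\Big(\sqrt sH_N(\sigma^\ell)+\sum_{i\ge1}\big(h+\sqrt{1-s}\,z_{i,\alpha}^\ell\big)\sigma_i^\ell+\sqrt{sN}\,z_{0,\alpha}^\ell\Big)\Big).
\]
Since $\Delta\ge0$, integration by parts gives
\[
\varphi'(s)\le\frac N2\max_{A_Q}\sum_{\ell,\ell'}\Delta(R_{\ell\ell'},Q_{\ell\ell'})\le Cn^2w^2N.
\]
By \eqref{eq:rpc}, $\varphi(1)$ is the left side of the lemma plus
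\[
\frac N2\sum_{(J,\mathcal C)}|\mathcal C|^2\int_J\frac{\zeta}{|\mathcal C|}\,\vartheta'\,dt=\frac{nN}2\int_0^1\vartheta'\zeta\,dt.
\]

At $s=0$, drop the constraint $A_Q$. The recursion \eqref{eq:rpc} can then be run separately on each block and on each remaining site. Consider one site, with $\lambda=0$. By backward induction, the recursion produces $\sum_\ell u(r_\ell,x_\ell)$, where $r_\ell$ and $x_\ell$ are the time and the field reached by replica $\ell$. Indeed, the replicas of a segment share their field and contribute $|\mathcal C|u$. The parameter $\zeta/|\mathcal C|$ turns the recursion into the Cole--Hopf step for \eqref{eq:pde}. So each site contributes $nu(0,h)$.

By \eqref{eq:girs}, the weights of this recursion are the transition densities of \eqref{eq:sde}. Under these weights, the spins therefore have law $\mu_Q$. All parameters are at most $1$. By Jensen's inequality at each level, the term $\lambda f$ raises the value of a block by at most $\log\mu_Q^{\otimes k}(e^{\lambda f})$. Hoeffding's lemma completes the proof.
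\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:spins}}]
It suffices to compare the means of $f$ under the two laws. If $h=0$, both laws are invariant under flipping a replica, so we may assume that $f$ is invariant too.

There are at most $(1+1/w)^{n^2}$ ultrametric matrices with off-diagonal entries in $\{t_j\}$. We use Lemma \ref{lem:tree} with $\lambda=4y$, Corollary \ref{cor:free}, and Gaussian concentration. With probability at least $1-e^{-c\sqrt N}$, all these matrices $Q'$ satisfy
\[
G_N^{\otimes n}\big(A_{Q'}\cap\{\bar f>\mu_{Q'}^{\otimes k}(f)+y\}\big)\le\exp\big(-2My^2+Cn^2w^2N\big).
\]
Choose $y=C'\sqrt k\,nw$ with $C'$ large, so that the right side is at most $e^{-n^2w^2N}$. Sum over $Q'$, and over the $2^n$ flips if $h=0$. By the symmetry between sites and Lemma \ref{lem:round},
\[
\E f=\E\bar f\le\E\mu_{\hat Q}^{\otimes k}(f)+C\sqrt k\,nw+Cn^4w.
\]

It remains to replace $\hat Q$ by $Q$. Build both driving processes \eqref{eq:driving} from the same Brownian motions. For each $\ell$, their increments differ only on a set of times of measure at most $2nw$. The drift in \eqref{eq:sde} is Lipschitz, so the two versions of $X_1^\ell$ differ by at most $C\sqrt{nw}$ in $L^1$. Hence
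\[
d_{\rm TV}\big(\mu_Q^{\otimes k},\mu_{\hat Q}^{\otimes k}\big)\le Ckn^{3/2}\sqrt w.
\]
Altogether, $\E f\le\E\mu_Q^{\otimes k}(f)+Ckn^4\sqrt w$. Since $f$ was arbitrary, the theorem follows.
\end{proof}

\section{Quenched spin statistics}

\begin{proof}[\textbf{Proof of Corollary \ref{cor:quenched}}]
Average $f$ over $r$ disjoint groups of $n$ replicas. At finite $N$, the groups are independent given the disorder. In the limiting array, they are conditionally independent by de Finetti's theorem. So the two averages are within $r^{-1/2}$ in $L^1$ of $\langle f\rangle$ and $\langle f\rangle_\infty$, respectively.

Let $\varepsilon=kn^4N^{-c_0}$, which we may assume to be at most $1$. By Theorem \ref{thm:spins} for $rn$ replicas, the laws of the two averages are within $Cr^4\varepsilon$ in total variation. Take $r=\lceil\varepsilon^{-2/9}\rceil$.
\end{proof}

\appendix
\section{Appendix}

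\subsection{The Parisi equation and the local field process}
For a nondecreasing $\pi:[0,1]\to[0,1]$, let $u^\pi$ solve \eqref{eq:pde} with $\pi$ in place of $\zeta$. It is even in $x$. By \cite{AC,JT},
\begin{equation}\label{eq:bounds}
\begin{gathered}
|u^\pi_x|\le1,\qquad\frac c{\cosh^2x}\le u^\pi_{xx}\le1,\qquad|u^\pi_{xxx}|\le C,\\
\|u^\pi-u^{\pi'}\|_\infty+\|u_x^\pi-u_x^{\pi'}\|_\infty\le C\int_0^1|\pi-\pi'|\,dt.
\end{gathered}
\end{equation}
The constants are uniform in $\pi$, and under $\xi\mapsto b\xi$ for $b\le1$.

Let $X$ be the local field process for $\pi$. By It\^o's formula, $m_t=u^\pi_x(t,X_t)$ is a martingale. With $\Gamma(t)=\E m_t^2$ and all functions evaluated along $X$,
\begin{gather}
\Gamma'=\xi''\,\E(u^\pi_{xx})^2,\qquad\frac d{dt}\E(u^\pi_{xx})^2=\xi''\,\E\big[(u^\pi_{xxx})^2-2\pi(u^\pi_{xx})^3\big],\label{eq:gamma}\\
\E(u^{\pi'}-u^\pi)(r,X_r)=\frac12\int_r^1\xi''\,\E\big[(\pi'-\pi)(u_x^{\pi'})^2+\pi(u_x^{\pi'}-u_x^\pi)^2\big]\,dt.\label{eq:diff}
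\end{gather}
Let $y(t)=\int_0^t\sqrt{\xi''}\,dW$ and $X_0=x$. By Girsanov's theorem, the law of $X$ has density
\begin{equation}\label{eq:girs}
\exp\int_0^1\pi(t)\,du^\pi(t,x+y(t))=2\cosh(x+y(1))\exp\Big(-\int u^\pi(r,x+y(r))\,d\pi(r)\Big)
\end{equation}
relative to that of $x+y$. We also have \cite{AC,JT}
\begin{equation}\label{eq:control}
u^\pi(0,x)=\max_v\E\Big[\log2\cosh\Big(x+y(1)+\int_0^1\xi''\pi v\,dt\Big)-\frac12\int_0^1\xi''\pi v^2\,dt\Big].
\end{equation}
The maximum is over adapted controls with $|v|\le1$, and it is attained at $v=m$. In particular, the Parisi functional
\begin{equation}\label{eq:P}
\cP(\pi,x)=u^\pi(0,x)-\frac12\int_0^1\vartheta'\pi\,dt
\end{equation}
is jointly convex. By \eqref{eq:diff}, its derivative in the direction $\pi'-\pi$ is $\frac12\int\xi''(\pi'-\pi)(\Gamma-t)\,dt$.

The Parisi measure $\zeta$ is the unique minimizer of $\cP(\cdot,h)$ \cite{AC}. Guerra's bound \cite{Gue} and the Parisi formula \cite{Tal} state that, for every field $h$,
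\begin{equation}\label{eq:guerra}
F_N\le\cP(\pi,h)\ \text{ for all }N\text{ and }\pi,\qquad\lim_{N\to\infty}F_N=\min_\pi\cP(\pi,h).
\end{equation}

\subsection{Ruelle probability cascades}
See \cite[Chapter 2]{PanBook} for the following facts. Let $(v_\alpha)_{\alpha\in\mathbb N^r}$ be the cascade with parameters $0<x_1<\dots<x_r<1$. Attach independent Gaussian vectors to the edges of the tree, identically distributed within each level. Let $A_r$ be a Lipschitz function of the vectors along a path, with value $A_r(\alpha)$ on the path to $\alpha$. Then
\begin{equation}\label{eq:rpc}
\E\log\sum_\alpha v_\alpha e^{A_r(\alpha)}=A_0,\qquad A_{j-1}=\frac1{x_j}\log\E_je^{x_jA_j},
\end{equation}
where $\E_j$ averages over the vector at level $j$. When the $x_j$ are the values of a step function $\pi$, this recursion is the Cole--Hopf solution of the equation for $u^\pi$.

The overlap array $Q$ of the cascade with parameter $\zeta$ is ultrametric, and its law is invariant under permutations of the replicas. It satisfies the Ghirlanda--Guerra identities: for $n\ge1$,
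\begin{equation}\label{eq:gg}
\Law\big(Q_{1,n+1}\,\big|\,(Q_{\ell\ell'})_{\ell,\ell'\le n}\big)=\frac1n\Big(\zeta+\sum_{\ell=2}^n\delta_{Q_{1\ell}}\Big).
\end{equation}

\subsection{Log-concave measures}\label{app:lc}
We call a probability measure \emph{strongly log-concave} if its density relative to the standard Gaussian measure is log-concave. We use three classical results.
\begin{enumerate}
\item Under such a measure, a $K$-Lipschitz function is sub-Gaussian with variance proxy $K^2$ \cite{Led}.
\item Marginals of log-concave functions are log-concave (Pr\'ekopa \cite{Pre}).
\item If $\nabla^2V\le K^2$, the Brenier map from $e^{-V}dx$ to a strongly log-concave measure is $K$-Lipschitz (Caffarelli \cite{Caf}).
\end{enumerate}

Let $g\sim\nu$, where $\nu$ has density $f$ relative to the standard Gaussian measure and $U=\nabla\log f$ is bounded. For $\varepsilon\le1/2$, let $\nu_\varepsilon$ and $f_\varepsilon$ be the law and the density of $g_\varepsilon=\sqrt{1-\varepsilon}\,g+\sqrt\varepsilon\,z$. Differentiating the Ornstein--Uhlenbeck semigroup in space and in time gives
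\begin{equation}\label{eq:ou}
\nabla\log f_\varepsilon(g_\varepsilon)=\sqrt{1-\varepsilon}\,\E[U(g)\,|\,g_\varepsilon],\qquad\Ent(\nu)-\Ent(\nu_\varepsilon)\le\varepsilon\sup|U|^2.
\end{equation}
Suppose that $T(x)=x+s(x)$ is a Lipschitz Brenier map from $\nu_\varepsilon$ to $\nu'$. Change variables, use $\log\det(1+\nabla s)\le\operatorname{div}s$, and integrate by parts. This gives
\begin{equation}\label{eq:tangent}
\Ent(\nu')-\Ent(\nu_\varepsilon)=\int\Big((x,s)+\frac{|s|^2}2-\log\det(1+\nabla s)\Big)d\nu_\varepsilon\ge\int(s,\nabla\log f_\varepsilon)\,d\nu_\varepsilon.
\end{equation}

\begin{thebibliography}{99}
\bibitem{AL} P. M. Aronow and P. Lopatto. Overlap structure of mixed even $p$-spin models. arXiv:2609.17442, 2026.
\bibitem{AC} A. Auffinger and W.-K. Chen. The Parisi formula has a unique minimizer. \emph{Comm. Math. Phys.} 335:1429--1444, 2015.
\bibitem{AJ} A. Auffinger and A. Jagannath. On spin distributions for generic $p$-spin models. \emph{J. Stat. Phys.} 174:316--332, 2019.
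\bibitem{BS} E. Bolthausen and A.-S. Sznitman. On Ruelle's probability cascades and an abstract cavity method. \emph{Comm. Math. Phys.} 197:247--276, 1998.
\bibitem{BM} J. Boursier and J.-C. Mourrat. Free energy of non-convex multi-species Ising spin glasses with external fields. arXiv:2610.18350, 2026.
\bibitem{Caf} L. Caffarelli. Monotonicity properties of optimal transportation and the FKG and related inequalities. \emph{Comm. Math. Phys.} 214:547--563, 2000.
\bibitem{CHI} H.-B. Chen, F.-H. Ho and V. Issa. Free energy of non-convex vector spin glasses. arXiv:2610.18744, 2026.
\bibitem{DH} H. Du and B. Huang. Overlap distribution of the critical Sherrington--Kirkpatrick model. arXiv:2608.08752, 2026.
\bibitem{FP} S. Franz and G. Parisi. Recipes for metastable states in spin glasses. \emph{J. Physique I} 5:1401--1415, 1995.
\bibitem{Gue} F. Guerra. Broken replica symmetry bounds in the mean field spin glass model. \emph{Comm. Math. Phys.} 233:1--12, 2003.
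\bibitem{JT} A. Jagannath and I. Tobasco. A dynamic programming approach to the Parisi functional. \emph{Proc. Amer. Math. Soc.} 144:3135--3150, 2016.
\bibitem{Led} M. Ledoux. \emph{The Concentration of Measure Phenomenon}. American Mathematical Society, 2001.
\bibitem{PanUM} D. Panchenko. The Parisi ultrametricity conjecture. \emph{Ann. of Math.} 177:383--393, 2013.
\bibitem{PanBook} D. Panchenko. \emph{The Sherrington--Kirkpatrick Model}. Springer, 2013.
\bibitem{PanSD} D. Panchenko. Spin glass models from the point of view of spin distributions. \emph{Ann. Probab.} 41:1315--1361, 2013.
\bibitem{Pre} A. Pr\'ekopa. On logarithmic concave measures and functions. \emph{Acta Sci. Math. (Szeged)} 34:335--343, 1973.
\bibitem{Tal} M. Talagrand. The Parisi formula. \emph{Ann. of Math.} 163:221--263, 2006.
\bibitem{TalBook} M. Talagrand. \emph{Mean Field Models for Spin Glasses, Volume II}. Springer, 2011.
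\end{thebibliography}

\end{document}
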